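\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Almost reducibility of subcritical cocycles]{Almost reducibility of subcritical cocycles\\ in infinite dimension and with several frequencies}
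\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first prove Avila's almost reducibility conjecture for one-frequency analytic cocycles of bounded operators on a Hilbert space, with an estimate that does not depend on the dimension. We then prove a stable form of the conjecture for any number of frequencies and with no Diophantine condition. An analytic matrix cocycle over a minimal translation can be conjugated arbitrarily close to the identity, after adding constant summands, if and only if it is subcritical and its class in $K^1$ vanishes. Without any topological hypothesis, a cocycle is subcritical if and only if the direct sum of infinitely many copies of it is almost reducible.
\end{abstract}
\maketitle

\section{Introduction}
Let $\T^d_h=\{x\in\C^d/\Z^d:\max_j|\operatorname{Im}x_j|\leq h\}$, where $h>0$, and let $\cH$ be a separable complex Hilbert space. We write $\cO_h(\cH)$ for the Banach algebra of norm continuous maps from $\T_h^d$ to the bounded operators on $\cH$ which are holomorphic in the interior. Its norm is the supremum norm $\|\cdot\|_h$, and $\cG_h(\cH)$ is its group of invertible elements. An analytic quasi-periodic cocycle is a pair $(\alpha,A)$ with $\alpha\in\R^d$ and $A\in\cG_h(\cH)$. Its iterates, and its conjugate by $B\in\cG_h(\cH)$, are
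\begin{equation}
A_n(x)=A(x+(n-1)\alpha)\cdots A(x),\qquad A^B(x)=B(x+\alpha)A(x)B(x)^{-1}.
\end{equation}
We call the cocycle \emph{subcritical} on $\T^d_h$ if the growth rate
\begin{equation}
\gamma_h(A)=\lim_{n\to\infty}\frac1n\log\max\{\|A_n\|_h,\|A_n^{-1}\|_h\}
\end{equation}
is zero. For matrices over a minimal translation, this says that all Lyapunov exponents of $A(\cdot+iy)$ vanish for $\max_j|y_j|\leq h$. We call the cocycle \emph{almost reducible} on $\T^d_h$ if
\begin{equation}\label{AR}
\inf_{B\in\cG_h(\cH)}\|A^B-I\|_h=0.
\end{equation}
The customary definition allows any constant in place of $I$, so \eqref{AR} is a strong form of it.

Almost reducibility was first obtained for cocycles close to a constant, through works of Eliasson \cite{El}, Avila--Jitomirskaya \cite{AJ} and Hou--You \cite{HY}, among others. Avila's almost reducibility conjecture, a main component of his global theory \cite{Av2}, asserts that subcriticality alone is enough. For $d=1$ and $\SL(2,\R)$ it was proved by Avila \cite{Av1,Av3}, see also Ge \cite{Ge}. Matrices of arbitrary finite size were treated recently in \cite{IM}, where almost reducibility is derived from the existence of almost invariant metrics.

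This leaves two natural questions. Does the conjecture hold for operators on an infinite dimensional space? What part of it holds for several frequencies, when no arithmetic condition is imposed? Our first result answers the first question, uniformly in the dimension.

\begin{theorem}\label{thm1}
Let $d=1$, let $\alpha$ be irrational, and let $0<h<h_0$ and $\delta>0$. There is $\epsilon>0$, depending only on $\alpha,h,h_0,\delta$, with the following property. Let $\cH$ be any separable Hilbert space and let $A\in\cG_{h_0}(\cH)$ satisfy $\gamma_{h_0}(A)<\epsilon$. If $\dim\cH<\infty$, assume also that $\det A$ has winding number zero. Then $\|A^B-I\|_h<\delta$ for some $B\in\cG_h(\cH)$.
\end{theorem}

\begin{corollary}[Almost reducibility in Hilbert space]\label{cor1}
Let $d=1$, let $\alpha$ be irrational and let $A\in\cG_{h_0}(\cH)$. Then $(\alpha,A)$ is subcritical on $\T_h$ for all $h<h_0$ if and only if it is almost reducible on $\T_h$ for all $h<h_0$.
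\end{corollary}

Like \cite{IM}, we work with an almost invariant metric. We use it as boundary data for the Dirichlet problem for the Hermitian--Einstein equation, which on a Riemann surface is the equation of a flat metric \cite{Do}. For operators, this problem is solved by the factorization theorem of Devinatz \cite{De}. The maximum principle then reduces the cocycle to two almost commuting unitary operators. In a fixed finite dimension one could finish by compactness. In general, such a pair need not be close to a commuting pair, as Voiculescu \cite{Vo2} showed. For matrices we identify the obstruction with the winding number of $\det A$. In infinite dimension we use the irrationality of $\alpha$ to spread the essential spectrum of the pair over the two-torus, and the pair can then be absorbed into a commuting one.

We turn to the second question. For $d\geq2$ flat metrics cannot have arbitrary boundary values, and the argument above is no longer available. Moreover, the local theory is known to be much more sensitive to the frequency, see Bourgain \cite{Bo}. We prove that a stable form of the conjecture nevertheless holds over every minimal translation, with no loss of analyticity. Recall that the class $[A]\in K^1(\T^d)$ vanishes exactly when $A\oplus I_s$ is homotopic to a constant for some $s$.

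\begin{theorem}\label{thm2}
Let $d\geq1$, let $1,\alpha_1,\dots,\alpha_d$ be rationally independent and let $A\in\cG_h(\C^r)$. The following are equivalent.
\begin{enumerate}
\item $(\alpha,A)$ is subcritical on $\T^d_h$ and $[A]=0$ in $K^1(\T^d)$.
\item For every $\delta>0$ there are $m\geq1$, a constant matrix $D\in\GL(m,\C)$ and $B\in\cG_h(\C^{r+m})$ such that $\|(A\oplus D)^B-I\|_h<\delta$.
\end{enumerate}
In $(2)$ one can choose $D$ with a single eigenvalue, lying in $(1,1+\delta)$.
\end{theorem}

Every map to $\SL(2,\R)$ is null-homotopic in $\SL(2,\C)$. Hence the topological condition disappears in the original setting of the conjecture.

\begin{corollary}[Stable almost reducibility]
An analytic $\SL(2,\R)$ cocycle over any minimal translation of $\T^d$ is subcritical on $\T^d_h$ if and only if it has property $(2)$ of Theorem \ref{thm2}.
\end{corollary}

The proof of Theorem \ref{thm2} uses no small divisor estimate. Let $U$ be the translation by $\alpha$. We approximate the resolvent of the difference operator $U-A$, on both sides of a thin annulus, by products of elementary matrices that are rational in $U$. This produces a difference equation of high order, which in a suitable basis is a cocycle close to a unitary constant. The poles of the elementary matrices account for the summand $D$.

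If one stabilizes by copies of $A$ itself, then the topological condition is not needed, and $\cH$ is again arbitrary. We write $A^{\oplus\infty}=A\oplus A\oplus\cdots$.

\begin{theorem}\label{thm3}
Let $d\geq1$, $\alpha\in\R^d\setminus\mathbb{Q}^d$ and $A\in\cG_h(\cH)$. Then
\begin{center}
$(\alpha,A)$ is subcritical on $\T^d_h$ $\Leftrightarrow$ $(\alpha,A^{\oplus\infty})$ is almost reducible on $\T^d_h$.
\end{center}
\end{theorem}

The hypothesis on $\alpha$ cannot be dropped, see Remark \ref{cohn}. We stress that for $d\geq2$ we prove only these stable statements. We do not decide whether every subcritical $\SL(2,\R)$ cocycle over a minimal translation of $\T^d$ is itself almost reducible. Also, all our conjugacies are complex.

\textbf{Organization of this paper.} Section 2 collects two elementary lemmas and the results that we quote. Section 3 deals with one frequency and contains the proofs of Theorem \ref{thm1} and Corollary \ref{cor1}. Theorems \ref{thm2} and \ref{thm3} are proved in Section 4.

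\section{Preliminaries}
We put $A_0=I$ and $A_{-n}(x)=A_n(x-n\alpha)^{-1}$, so that $A_{n+1}(x)=A_n(x+\alpha)A(x)$ for all $n\in\Z$. We write $\cO_h=\cO_h(\C)$ and $e_k(x)=e^{2\pi ik\cdot x}$ for $k\in\Z^d$. The span $\cP$ of the functions $e_k$ is dense in $\cO_h$ by Fej\'er's theorem.

By the maximum principle, the norm $\|\cdot\|_h$ is attained on the finitely many tori $\operatorname{Im}x\in\{\pm h\}^d$. Together with Furman's uniform upper bound for uniquely ergodic systems \cite{Fu}, this gives the description of subcriticality by Lyapunov exponents mentioned in the introduction. We only use the definition by $\gamma_h$.

\begin{lemma}\label{necessary}
If $\|A^B-I\|_h\leq\delta<1$, then $\gamma_h(A)\leq-\log(1-\delta)$.
\end{lemma}
\begin{proof}
We have $(A^B)_n(x)=B(x+n\alpha)A_n(x)B(x)^{-1}$, so $\gamma_h(A)=\gamma_h(A^B)$. Both $A^B$ and its inverse have norm at most $(1-\delta)^{-1}$.
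\end{proof}

The next lemma allows us to aim at an arbitrary unitary constant.

\begin{lemma}\label{resonance}
Let $\alpha\notin\mathbb{Q}^d$ and $\delta>0$. There is $\delta_1=\delta_1(\alpha,h,\delta)>0$ such that, if $\|A-V\|_h<\delta_1$ for a constant unitary $V$, then $\|A^B-I\|_h<\delta$ for some $B\in\cG_h(\cH)$.
\end{lemma}
\begin{proof}
We may assume that $\alpha_1$ is irrational. Choose $k_0$ so that the numbers $e^{2\pi ik\alpha_1}$, $|k|\leq k_0$, are $\delta/2$-dense in the unit circle. There are spectral projections $\Pi_k$ of $V$ with sum $I$ and $\|(V-e^{2\pi ik\alpha_1})\Pi_k\|\leq\delta/2$. For $B=\sum_ke^{-2\pi ikx_1}\Pi_k$ we have $\|V^B-I\|_h\leq\delta/2$ and $\|B^{\pm1}\|_h\leq e^{2\pi k_0h}$. So we can take $\delta_1=e^{-4\pi k_0h}\delta/2$.
\end{proof}

We shall use the following three known results.

\begin{proposition}[Devinatz \cite{De}, see also \cite{RR}]\label{devinatz}
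Let $K$ be a weakly measurable function on the unit circle whose values are positive operators on $\cH$, with $cI\leq K\leq c^{-1}I$ for some $c>0$. There is a holomorphic function $G$ on the unit disc, with values in the invertible operators on $\cH$, such that $G$ and $G^{-1}$ are bounded and the strong nontangential boundary values satisfy $G^*G=K$ almost everywhere.
\end{proposition}

Here $G$ is the outer factor of $K$. Multiplication by $G$ on the Hardy space has dense range and is bounded below, which is why $G^{-1}$ is bounded and holomorphic.

\begin{proposition}[Gong--Lin \cite{GLi}, Eilers--Loring--Pedersen \cite{ELP}]\label{matrices}
For every $\theta>0$ there is $\eta\in(0,1)$ with the following property. If $T,W$ are unitary matrices of any size such that
\begin{equation}\label{index}
\|TW-WT\|<\eta,\qquad\tr\log(TWT^{-1}W^{-1})=0,
\end{equation}
then there are commuting unitary matrices $T_1,W_1$ with $\|T-T_1\|<\theta$ and $\|W-W_1\|<\theta$.
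\end{proposition}

The trace in \eqref{index}, divided by $2\pi i$, is the winding number invariant of Exel--Loring \cite{EL}.

\begin{proposition}[Arens \cite{Ar}, see also \cite{Ta}]\label{arens}
An invertible matrix over a commutative unital Banach algebra lies in the identity component of the invertible matrices if and only if its Gelfand transform is null-homotopic.
\end{proposition}

The maximal ideal space of $\cO_h$ is $\T^d_h$, which retracts onto $\T^d$. Therefore every null-homotopic element of $\cG_h(\C^n)$ is a finite product of exponentials.

\section{Almost reducibility with one frequency}
In this section $d=1$, $\alpha\in(0,1)$ is irrational, and $S=\{x\in\C:|\operatorname{Im}x|<h_0\}$. We begin with a form of the Schwarz lemma.

\begin{lemma}\label{schwarz}
For every compact $\Omega\subset S$ there is a constant $C_\Omega$ such that the following holds. If $F$ is a holomorphic operator function on $S$ with $\|F^{\pm1}\|\leq e^{\epsilon}$, where $0\leq\epsilon\leq1$, then $\|F(x)-F(0)\|\leq C_\Omega\sqrt\epsilon$ on $\Omega$.
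\end{lemma}
\begin{proof}
Let $\zeta$ be a conformal map from $S$ to the unit disc with $\zeta(0)=0$, and expand $F=\sum_{m\geq0}F_m\zeta^m$. For a unit vector $\xi$ we have $\sum_m\|F_m\xi\|^2\leq e^{2\epsilon}$ and $\|F_0\xi\|\geq e^{-\epsilon}$. By the Cauchy--Schwarz inequality,
\[
\|(F(x)-F(0))\xi\|^2\leq(e^{2\epsilon}-e^{-2\epsilon})\frac{|\zeta(x)|^2}{1-|\zeta(x)|^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{flat}
Suppose $\gamma_{h_0}(A)<\epsilon$. There are a holomorphic operator function $G$ on $S$, with $G^{\pm1}$ bounded, and a constant unitary $T$ such that $G(x+1)=TG(x)$ and
\begin{equation}\label{F}
F(x)=G(x+\alpha)A(x)G(x)^{-1}
\end{equation}
satisfies $\|F^{\pm1}\|\leq e^\epsilon$ and $F(x+1)=TF(x)T^{-1}$ on $S$.
\end{proposition}
\begin{proof}
As in Rota's renorming argument \cite{Ro}, put
\[
K(x)=\sum_{n\in\Z}e^{-2\epsilon|n|}A_n(x)^*A_n(x).
\]
The series converges uniformly on $\overline S$. Its sum is continuous, $1$-periodic, bounded and at least $I$. Shifting the index gives
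\begin{equation}\label{almostinv}
e^{-2\epsilon}K(x)\leq A(x)^*K(x+\alpha)A(x)\leq e^{2\epsilon}K(x).
\end{equation}
Proposition \ref{devinatz}, transported to $S$, provides $G$ with $G^*G=K$ almost everywhere on $\partial S$. The functions $F^{\pm1}$ are bounded and holomorphic. By \eqref{almostinv} their boundary values have norm at most $e^\epsilon$, and the maximum principle gives the same bound on $S$. Since $K$ is periodic, the same reasoning shows that $T(x)=G(x+1)G(x)^{-1}$ satisfies $\|T^{\pm1}\|\leq1$. Hence $T$ is unitary, and it is constant by Lemma \ref{schwarz} with $\epsilon=0$. The last identity follows from \eqref{F}.
\end{proof}

To deal with $T$ in infinite dimension we need two lemmas on almost commuting unitaries.

\begin{lemma}\label{essential}
For every $\eta_1>0$ there is $\eta>0$ with the following property. Let $T,W$ be unitaries on an infinite dimensional $\cH$ with $\|TW-WT\|<\eta$. Then there are an orthogonal splitting $\cH=\cH_0\oplus\cH_1$ with $\cH_0\neq0$ and $\dim\cH_1=\infty$, unitaries $T_0,W_0$ on $\cH_0$, and numbers $t,w$ of modulus one, such that
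\[
\|T-T_0\oplus tI\|<\eta_1,\qquad\|W-W_0\oplus wI\|<\eta_1.
\]
\end{lemma}
\begin{proof}
Suppose that $(T_\nu,W_\nu)$ is a sequence of counterexamples on $\ell^2$ whose commutators tend to zero. Let $\mathcal Q$ be the Calkin algebra. The two sequences define commuting unitaries in $\ell^\infty(\mathcal Q)/c_0(\mathcal Q)$. Let $(t,w)$ be a point of their joint spectrum. Then the class of
\[
X_\nu=(T_\nu-t)^*(T_\nu-t)+(W_\nu-w)^*(W_\nu-w)
\]
is not invertible. So, given a small $s>0$, there is $\nu$ for which the spectral subspace of $X_\nu$ for $[0,s^2]$ is infinite dimensional. Let $\Pi\neq I$ be the projection onto an infinite dimensional closed subspace of it. We have $\|(T_\nu-t)\Pi\|\leq s$, and also $\|\Pi(T_\nu-t)\|\leq s$ because $T_\nu-t$ is normal. Thus $T_\nu$ is within $2s$ of $(I-\Pi)T_\nu(I-\Pi)+t\Pi$, and within $4s$ of the unitary part of this operator. The same holds for $W_\nu$. For $4s<\eta_1$ this is a contradiction.
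\end{proof}

The next lemma is an absorption argument of the kind introduced by Voiculescu \cite{Vo1} and used for almost commuting matrices by Davidson \cite{Da}. Fix $N\geq2$ and put $\omega=e^{2\pi i/N}$. Given $\cH_0$, let
\[
\cL=\bigoplus_{0\leq j,k<N}\cH_0,\qquad\cL^\infty=\cL\oplus\cL\oplus\cdots.
\]
On either space, let $T'$ and $W'$ act on the summands of index $(j,k)$ by $\omega^j$ and $\omega^k$ respectively.

\begin{lemma}\label{absorb}
There is $\eta_2=\eta_2(N)>0$ such that, for unitaries $T_0,W_0$ on $\cH_0$ with $\|T_0W_0-W_0T_0\|<\eta_2$, there is a unitary $\Theta:\cH_0\oplus\cL^\infty\to\cL^\infty$ with
\[
\|\Theta(T_0\oplus T')\Theta^{-1}-T'\|\leq\frac{35}{N},\qquad\|\Theta(W_0\oplus W')\Theta^{-1}-W'\|\leq\frac{35}{N}.
\]
\end{lemma}
\begin{proof}
Choose continuous functions $\varphi_j\geq0$ on the unit circle with $\sum_j\varphi_j^2=1$, where $\varphi_j$ is supported within distance $2\pi/N$ of $\omega^j$. Then
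\[
Y:\cH_0\to\cL,\qquad Y\xi=(\varphi_j(T_0)\varphi_k(W_0)\xi)_{j,k},
\]
is an isometry, and the spectral theorem gives
\[
\|YW_0-W'Y\|\leq\frac{2\pi}{N},\qquad\|YT_0-T'Y\|\leq\frac{2\pi}{N}+\sqrt N\max_k\|[\varphi_k(W_0),T_0]\|.
\]
Approximating each $\varphi_k$ by Laurent polynomials, we can choose $\eta_2$ so that both norms are at most $7/N$. The commutators of the projection $\Pi=YY^*$ with $T'$ and $W'$ then have norm at most $14/N$. The map
\[
\Theta(\xi,\zeta_1,\zeta_2,\dots)=\big(Y\xi+(I-\Pi)\zeta_1,\ \Pi\zeta_1+(I-\Pi)\zeta_2,\ \Pi\zeta_2+(I-\Pi)\zeta_3,\dots\big)
\]
is unitary. It is the sum of three terms, built from $Y$, $\Pi$ and $I-\Pi$. They intertwine the two pairs of operators up to errors $7/N$, $14/N$ and $14/N$.
\end{proof}

\begin{proposition}\label{twist}
For every $\theta>0$ there are $\eta,\Lambda>0$, depending only on $\alpha,h_0,\theta$, with the following property. Let $T,W$ be unitaries on $\cH$ with $\|TW-WT\|<\eta$, and assume \eqref{index} if $\dim\cH<\infty$. Then there are a holomorphic operator function $E$ on $S$ with $\|E^{\pm1}\|\leq\Lambda$ and a constant unitary $V$ such that, on $S$,
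\begin{equation}\label{twisteq}
\|E(x+1)TE(x)^{-1}-I\|\leq\theta,\qquad\|E(x+\alpha)WE(x)^{-1}-V\|\leq\theta.
\end{equation}
\end{proposition}
\begin{proof}
Note first that if $0\leq P\leq I$, then $\|e^{-2\pi iPx}\|\,\|e^{2\pi iPx}\|\leq e^{2\pi h_0}$ on $S$.

Suppose $\dim\cH<\infty$. By Proposition \ref{matrices}, the pair $T,W$ is within $\theta e^{-2\pi h_0}$ of a commuting pair $T_1,W_1$. Write $T_1=e^{2\pi iP}$, where $0\leq P\leq I$ and $P$ commutes with $W_1$. Then $E(x)=e^{-2\pi iPx}$ and $V=e^{-2\pi i\alpha P}W_1$ satisfy \eqref{twisteq}.

Suppose $\dim\cH=\infty$. Choose $N\geq 2$ with $36e^{2\pi h_0}/N\leq\theta/2$. Since $\alpha$ is irrational, there is $s_0$ such that the points $(e^{2\pi is},e^{2\pi i\alpha s})$ with $s\in[-s_0,s_0]$ are $1/N$-dense in the two-torus. Choose $\eta_1>0$ with
\[
5\eta_1<\eta_2(N),\qquad e^{2\pi h_0}e^{4\pi s_0h_0}\eta_1\leq\theta/2,
\]
and then $\eta\leq\eta_1$ as in Lemma \ref{essential}. In the splitting given by that lemma, the commutator of $T_0,W_0$ has norm at most $5\eta_1$. So Lemma \ref{absorb} applies and gives $\Theta$.

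Identify $\cH_1$ with $\cL^\infty$. Choose $s_{jk}\in[-s_0,s_0]$ with
\[
|te^{2\pi is_{jk}}-\omega^j|\leq1/N,\qquad|we^{2\pi i\alpha s_{jk}}-\omega^k|\leq1/N.
\]
Let $\Sigma$ and $P$ act on the summands of $\cL^\infty$ of index $(j,k)$ by $s_{jk}$ and $j/N$. Put $E_1(x)=I\oplus e^{2\pi i\Sigma x}$. Then
\[
\begin{split}
E_1(x+1)(T_0\oplus tI)E_1(x)^{-1}&=T_0\oplus te^{2\pi i\Sigma},\\
E_1(x+\alpha)(W_0\oplus wI)E_1(x)^{-1}&=W_0\oplus we^{2\pi i\alpha\Sigma},
\end{split}
\]
and these operators are within $1/N$ of $T_0\oplus T'$ and $W_0\oplus W'$. Finally put
\[
E(x)=e^{-2\pi iPx}\,\Theta\,E_1(x),\qquad V=e^{-2\pi i\alpha P}W',
\]
and identify the target $\cL^\infty$ with $\cH$ by any unitary. As $T'=e^{2\pi iP}$, both norms in \eqref{twisteq} are at most
\[
e^{2\pi h_0}\Big(\frac{35}{N}+\frac1N+e^{4\pi s_0h_0}\eta_1\Big)\leq\theta.
\]
We may take $\Lambda=e^{2\pi(1+s_0)h_0}$ in both cases.
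\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem \ref{thm1}}}]
Below, $C_1,C_2,C_3$ depend only on $h$ and $h_0$. We fix a small $\theta\in(0,1/2)$, to be specified at the end, and take $\eta,\Lambda$ from Proposition \ref{twist}. The number $\epsilon$ will be small in terms of these.

Let $G,T,F$ be given by Proposition \ref{flat}, and let $F(0)=W|F(0)|$ be the polar decomposition. Lemma \ref{schwarz} gives
\begin{equation}\label{FW}
\|F(x)-W\|\leq C_1\sqrt\epsilon\quad\text{on }\Omega=\{0\leq\operatorname{Re}x\leq1,\ |\operatorname{Im}x|\leq h\}.
\end{equation}
Since $F(1)=TF(0)T^{-1}$, we get $\|TW-WT\|\leq2C_1\sqrt\epsilon<\eta$ for small $\epsilon$.

Let us verify \eqref{index} when $\dim\cH<\infty$. The logarithmic derivative of $\det G$ is $1$-periodic, and $\|F(x)F(0)^{-1}-I\|<1$ on $[0,1]$. Hence \eqref{F} yields
\[
\tr\log\big(TF(0)T^{-1}F(0)^{-1}\big)=\int_0^1d\log\det F=\int_0^1d\log\det A=0.
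\]
Now replace $F(0)$ by $W|F(0)|^s$, $0\leq s\leq1$. The commutator stays close to $I$ and has determinant one. So the trace of its logarithm is continuous in $s$ and lies in $2\pi i\Z$, and it vanishes also at $s=0$.

Thus Proposition \ref{twist} applies in all cases and gives $E,V$. Put
\[
\widehat G=EG,\qquad R_n(x)=\widehat G(x+n)\widehat G(x)^{-1}\quad(n\in\Z).
\]
By \eqref{twisteq} we have $\|R_1-I\|\leq\theta$ on all of $S$, and therefore
\begin{equation}\label{Rn}
\|R_n-I\|\leq(1+2\theta)^{|n|}-1\leq2\theta|n|2^{|n|}.
\end{equation}
If $\Lambda^2C_1\sqrt\epsilon\leq\theta$, then \eqref{twisteq} and \eqref{FW} also give
\begin{equation}\label{nearV}
\|\widehat G(x+\alpha)A(x)\widehat G(x)^{-1}-V\|\leq2\theta\quad\text{on }\Omega.
\end{equation}

It remains to make $\widehat G$ periodic. The entire function $\chi(x)=\int_0^1e^{-\pi(x-t)^2}dt$ has Gaussian decay in $S$ and satisfies $\sum_n\chi(x+n)=1$. Define
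\[
B(x)=\sum_{n\in\Z}\chi(x+n)\widehat G(x+n)=J(x)\widehat G(x),\qquad J(x)=\sum_{n\in\Z}\chi(x+n)R_n(x).
\]
Then $B$ is holomorphic and $1$-periodic on $S$. By \eqref{Rn}, $\|J(x)-I\|\leq C_2\theta$ for $0\leq\operatorname{Re}x\leq2$. If $C_2\theta\leq1/2$, it follows that $B\in\cG_h(\cH)$, and \eqref{nearV} gives $\|A^B-V\|_h\leq C_3\theta$. We choose $\theta$ so that also $C_3\theta<\delta_1(\alpha,h,\delta)$, and conclude by Lemma \ref{resonance}.
\end{proof}

\begin{proof}[\textup{\textbf{Proof of Corollary \ref{cor1}}}]
Almost reducibility implies subcriticality by Lemma \ref{necessary}. Conversely, let $h<h'<h_0$ and $\gamma_{h'}(A)=0$. If $\dim\cH<\infty$, then $\int_0^1\log|\det A(x+iy)|dx=0$ for $|y|\leq h'$. The derivative of this integral in $y$ is $-2\pi$ times the winding number of $\det A$, which therefore vanishes. Now apply Theorem \ref{thm1} with $h'$ in place of $h_0$.
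\end{proof}

\begin{remark}
The winding number condition in Theorem \ref{thm1} is necessary, and it does not follow from a dimension-free bound on $\gamma_{h_0}$. Indeed, take the cyclic permutation matrix of size $r$ and replace one nonzero entry by $e^{2\pi ix}$. This cocycle has $\gamma_{h_0}=2\pi h_0/r$, and its determinant has winding number one.
\end{remark}

\section{Stable almost reducibility with several frequencies}
Until the end of the proof of Theorem \ref{thm2}, the numbers $1,\alpha_1,\dots,\alpha_d$ are rationally independent. We prove the following more precise result, which does not assume subcriticality.

\begin{proposition}\label{stable}
Let $A\in\cG_h(\C^r)$ with $[A]=0$, and let $\gamma_h(A)<\log\mu<\epsilon$. For every $\eta>0$ there are a constant matrix $D$ whose only eigenvalue is $\mu$, a constant matrix $C$ with $\|C^{\pm1}\|\leq e^\epsilon$, and a conjugacy $B$ on $\T^d_h$ such that $\|(A\oplus D)^B-C\|_h<\eta$.
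\end{proposition}

We first fix the algebraic setting. Let $R_h=\cO_h[U,U^{-1}]$ be the ring of difference operators, in which $Uf=f(\cdot+\alpha)U$, and let $R=\cP[U,U^{-1}]$. Coefficients are always written to the left of the powers of $U$. Suppose that a left $R_h$-module is free of finite rank over $\cO_h$, and write a basis as a column $Y$. Then $UY=AY$ for a cocycle $A$, and the basis $BY$ gives the cocycle $A^B$. So two cocycles obtained from the same module are conjugate.

For an $n\times n$ matrix $P$ over $R_h$ we put $\cM(P)=R_h^n/R_h^nP$, where $R_h^n$ consists of rows. Suppose that $P=\sum_{j=0}^NP_jU^j$ with $P_0,P_N$ invertible, and let $v$ be the column of the standard generators of $\cM(P)$. Division with remainder shows that the entries of $v,Uv,\dots,U^{N-1}v$ form a basis over $\cO_h$. In particular, $\cM(U-A)$ gives the cocycle $A$.

Let $\Gamma=\{\mu e^{2\pi ik\cdot\alpha}:k\in\Z^d\}$, a dense subset of the circle $|z|=\mu$. Let $R_\Gamma\supset R$ be the ring of finite sums $\sum_ke_k\phi_k(U)$, where the $\phi_k$ are rational functions with poles in $\Gamma\cup\{0,\infty\}$. Its multiplication is given by
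\begin{equation}\label{commute}
\phi(U)e_k=e_k\phi(e^{2\pi ik\cdot\alpha}U).
\end{equation}
By \eqref{commute}, the denominators of finitely many elements of $R_\Gamma$ can be cleared, on the left or on the right, by a polynomial in $U$ with roots in $\Gamma$. Let $R_\Gamma^0$ be the subring where all $\phi_k$ are regular at $0$ and $\infty$. Evaluation at $0$ and evaluation at $\infty$ are ring homomorphisms $R^0_\Gamma\to\cP$.

Finally, consider the Banach algebras
\[
\fB_\pm=\Big\{\sum_{j\geq0}f_jU^{\pm j}:\ f_j\in\cO_h,\ \sum_{j\geq0}\|f_j\|_he^{-\epsilon j}<\infty\Big\},\qquad\fB=\fB_+\times\fB_-.
\]
Matrices over $\fB_\pm$ are normed by the same sum, and $\fB$ carries the maximum of the two norms. Since $e^{-\epsilon}<\mu<e^\epsilon$, expansion at $0$ and at $\infty$ defines a homomorphism $R_\Gamma^0\to\fB$, written $X\mapsto(X_+,X_-)$.

\begin{lemma}\label{runge}
The image of $R^0_\Gamma$ is dense in $\fB$.
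\end{lemma}
\begin{proof}
As $\cP$ is dense in $\cO_h$, it suffices to show that $1$ and the $(U-\nu)^{-1}$, $\nu\in\Gamma$, span a dense subspace of the series with constant coefficients. Let a continuous functional on these series annihilate them all. Let $a_j,b_j=O(e^{-\epsilon j})$ be its values on $(U^j,0)$ and $(0,U^{-j})$. Then
\[
-\sum_{j\geq0}a_j\nu^{-j-1}+\sum_{j\geq1}b_j\nu^{j-1}=0\qquad(\nu\in\Gamma).
\]
This Laurent series converges for $e^{-\epsilon}<|\nu|<e^\epsilon$, so all its coefficients vanish. The value on $1$ then gives $b_0=0$.
\end{proof}

For $n\geq2$, let $E_n(R_\Gamma^0)$ be the group generated by the elementary matrices $I+bE_{ij}$, where $i\neq j$, $b\in R^0_\Gamma$, and $E_{ij}$ are the matrix units.

\begin{lemma}\label{elementary}
Let $Z=(Z_+,Z_-)\in\GL(n,\fB)$. Suppose that the constant terms of $Z_+$ and $Z_-$ are null-homotopic and have determinant one. Then $Z$ is a limit of elements of $E_n(R^0_\Gamma)$.
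\end{lemma}
\begin{proof}
Let $\mathfrak E$ be the closure of the image of $E_n(R_\Gamma^0)$ in $\GL(n,\fB)$. By the Trotter product and commutator formulas,
\[
\mathfrak g=\{a\in M_n(\fB):e^{ta}\in\mathfrak E\text{ for all }t\in\R\}
\]
is a closed real Lie algebra. By Lemma \ref{runge} it contains $bE_{ij}$ for all $b\in\fB$ and $i\neq j$. Hence it contains $[bE_{ij},cE_{ji}]=bcE_{ii}-cbE_{jj}$. It follows that $\mathfrak g$ contains every matrix whose trace lies in the closed span of the commutators in $\fB$. For $j\geq1$ and $l\neq0$ we have, in $\fB_\pm$,
\[
[e_l,e_{k-l}U^{\pm j}]=(1-e^{\pm2\pi ijl\cdot\alpha})e_kU^{\pm j},
\]
and the scalar factor is not zero. So $\mathfrak g$ contains every matrix whose two constant terms are trace-free.

Write $Z_\pm=Z^0_\pm Z_\pm^1$, where $Z^0_\pm$ is the constant term. By Proposition \ref{arens}, $Z^0_\pm$ is a product of exponentials of matrices over $\cO_h$. Removing the scalar parts of the exponents changes the product by a constant $n$-th root of unity. Such a constant is a product of elementary matrices, so $Z^0\in\mathfrak E$.

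For $0\leq t\leq1$, the substitution $U^{\pm1}\mapsto tU^{\pm1}$ is an endomorphism of $\fB_\pm$. It joins $I$ to $Z^1$ by a continuous path of invertible matrices with constant terms $I$. Subdividing this path, we write $Z^1$ as a product of exponentials of matrices with zero constant terms. Thus $Z^1\in\mathfrak E$.
\end{proof}

The next two lemmas describe a module $\cM(P)$ in two different bases.

\begin{lemma}\label{split}
Let $A\in\cG_h(\C^r)$ with $\gamma_h(A)<\log\mu$. Let $n=r+s$ and $A'=A\oplus\mu I_s$. Suppose that $Q\in M_n(R)$ is invertible over $R_\Gamma$, and is a polynomial in $U$ whose leading and constant coefficients are invertible. Then $\cM((U-A')Q)$ has a basis in which the cocycle is $A\oplus D$, where $D$ is a constant matrix whose only eigenvalue is $\mu$.
\end{lemma}
\begin{proof}
Write $(U-A')Q=P_1Q_1$ with $P_1=(U-A)\oplus I_s$ and $Q_1=(I_r\oplus(U-\mu)I_s)Q$. Right multiplication by $Q_1$ is injective on $R^n_h$, as one sees from the leading coefficients of its two factors. It therefore induces an exact sequence
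\begin{equation}\label{exact}
0\to\cM(P_1)\to\cM(P_1Q_1)\to\cM(Q_1)\to0,
\end{equation}
in which $\cM(P_1)=\cM(U-A)$.

We have $\cM(Q_1)=\cO_h\otimes_\cP M$ with $M=R^n/R^nQ_1$. Since $Q_1$ is invertible over $R_\Gamma$, there is a polynomial $q_1$ with roots in $\Gamma$ such that $q_1(U)Q_1^{-1}\in M_n(R)$. So $q_1(U)$ kills the standard generators of $M$. By \eqref{commute}, every element of $M$ is killed by some polynomial in $U$ with roots in $\Gamma$. Hence $M=\bigoplus_kM_k$, where $M_k$ is the generalized eigenspace of $U$ for $\mu e^{2\pi ik\cdot\alpha}$. These eigenvalues are distinct, and multiplication by $e_k$ maps $M_0$ bijectively onto $M_k$. Thus $M=\cP\otimes_\C M_0$. As $M$ is finitely generated over $R$ and $U$ acts locally finitely, $M_0$ is finite dimensional. A basis of $M_0$ is then an $\cO_h$-basis of $\cM(Q_1)$ in which the cocycle is a constant $D$ with the single eigenvalue $\mu$.

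By \eqref{exact}, the module $\cM(P_1Q_1)$ has a basis with cocycle $\begin{pmatrix}A&0\\b&D\end{pmatrix}$. The series
\[
X(x)=\sum_{j\geq0}D^{-j-1}b(x+j\alpha)A_j(x)
\]
converges uniformly on $\T^d_h$, because $\gamma_h(A)<\log\mu$. Its sum satisfies $DX=b+X(\cdot+\alpha)A$. So conjugation by $\begin{pmatrix}I&0\\X&I\end{pmatrix}$ removes $b$.
\end{proof}

The basis in the following lemma comes from a polynomial model, in the sense of Fuhrmann \cite{Fuh}, equipped with a Hardy space norm.

\begin{lemma}\label{companion}
Let $p$ be a monic scalar polynomial of degree $N$ with all its roots in $e^{-\epsilon}<|z|<e^\epsilon$. Let $P=\sum_{j=0}^NP_jU^j\in M_n(R_h)$ and put $P(x,z)=\sum_jP_j(x)z^j$. Suppose that
\begin{equation}\label{symbol}
\Big\|\frac{P(x,z)}{p(z)}-I\Big\|\leq\theta\leq\frac12\qquad\text{for }x\in\T^d_h\text{ and }|z|\notin(e^{-\epsilon},e^\epsilon).
\end{equation}
Then $\cM(P)$ has a basis in which the cocycle is within $4e^\epsilon\sqrt{2n}\,\theta$ of a constant matrix $C$ with $\|C^{\pm1}\|\leq e^\epsilon$.
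\end{lemma}
\begin{proof}
Taking $z=0$ and $z\to\infty$ in \eqref{symbol} shows that $P_0$ is invertible and $\|P_N-I\|_h\leq\theta$. So $c(x,z)=P_N(x)^{-1}P(x,z)-p(z)I$ has degree less than $N$ in $z$, and $\|c/p\|\leq4\theta$ for $|z|=e^{\pm\epsilon}$.

Let $\|\cdot\|_2$ be the $L^2$ norm on the union of the two circles $|z|=e^{\pm\epsilon}$, each with its normalized arc length measure. On the polynomials of degree less than $N$ we use the Hilbert norm $\|f\|=\|f/p\|_2$. Let $\lambda(f)$ be the coefficient of $z^{N-1}$ in $f$, and put $Lf=zf-\lambda(f)p$. The function $zf/p$ is holomorphic on $|z|\geq e^\epsilon$ with value $\lambda(f)$ at $\infty$, and on $|z|\leq e^{-\epsilon}$ with value $0$ at the origin. These values are its means over the two circles. Hence $|\lambda(f)|\leq e^\epsilon\|f\|$ and
\[
\|Lf\|^2=\|zf/p-\lambda(f)\|_2^2=\|zf/p\|_2^2-|\lambda(f)|^2+|\lambda(f)|^2=\|zf/p\|^2_2.
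\]
Consequently $\|L^{\pm1}\|\leq e^\epsilon$.

Let $f_1,\dots,f_N$ be an orthonormal basis. Write $Lf_a=\sum_bL_{ab}f_b$ and $c(x,z)=\sum_bc_b(x)f_b(z)$. The entries of the columns $f_a(U)v$ form a basis of $\cM(P)$. The relation $Pv=0$ reads $p(U)v=-\sum_bc_bf_b(U)v$, and so
\[
Uf_a(U)v=\sum_b\big(L_{ab}I-\lambda(f_a)c_b(x)\big)f_b(U)v.
\]
The block matrix $C=(L_{ab}I)$ satisfies $\|C^{\pm1}\|\leq e^\epsilon$. For the remaining term we use Hilbert--Schmidt norms and Parseval's identity:
\[
\sum_{a,b}|\lambda(f_a)|^2\|c_b(x)\|_{HS}^2\leq e^{2\epsilon}\cdot2n(4\theta)^2.\qedhere
\]
\end{proof}

It is essential that the bound in Lemma \ref{companion} does not involve $N$.

\begin{proof}[\textup{\textbf{Proof of Proposition \ref{stable}}}]
Choose $s\geq1$ such that $A'=A\oplus\mu I_s$ is null-homotopic, and put $n=r+s$. Note that $\gamma_h(A')=\log\mu<\epsilon$. Fix $\theta\in(0,1/2]$ with $4e^\epsilon\sqrt{2n}\,\theta<\eta$.

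We first normalize the determinant. Write $\det A'=e^{\varphi}$ with $\varphi\in\cO_h$, let $\varphi_0$ be the mean of $\varphi$, and put
\[
\kappa=e^{\varphi_0/n},\qquad u=e^{(\varphi-\varphi_0)/n}.
\]
The mean of $\log|\det A'_j|$ over the real torus is $j\operatorname{Re}\varphi_0$, so $\big|\log|\kappa|\big|\leq\gamma_h(A')<\epsilon$. Conjugating $A$ by a scalar $e^{\psi}$, $\psi\in\cP$, adds $r(\psi(\cdot+\alpha)-\psi)$ to $\varphi$. Every trigonometric polynomial of mean zero has this form. We may therefore assume that $\|u-1\|_h\leq\theta/2$.

Next we invert $U-A'$ in the rings $\fB_+[U^{-1}]$ and $\fB_-[U]$. We have
\[
(A'^{-1}U)^j=(A'_j)^{-1}U^j,\qquad(U^{-1}A')^j=A'_j(\cdot-j\alpha)U^{-j}.
\]
Since $\gamma_h(A')<\epsilon$, the corresponding Neumann series converge in $M_n(\fB_+)$ and $M_n(\fB_-)$. Hence
\[
\begin{split}
Z_+&=(U-A')^{-1}u\,(U-\kappa)=(I-A'^{-1}U)^{-1}A'^{-1}u\,(\kappa-U),\\
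Z_-&=(U-A')^{-1}(U-\kappa)=(I-U^{-1}A')^{-1}(1-\kappa U^{-1})
\end{split}
\]
define an element of $\GL(n,\fB)$. Its constant terms are $\kappa uA'^{-1}$ and $I$. Both are null-homotopic and have determinant one, so Lemma \ref{elementary} applies.

The linear map $X\mapsto(U-A')X(U-\kappa)^{-1}$ is bounded on $M_n(\fB_+)$. It is also bounded on $M_n(\fB_-)$, where it equals
\[
X\mapsto(I-A'U^{-1})(UXU^{-1})(1-\kappa U^{-1})^{-1}.
\]
It sends $Z_+$ to $uI$ and $Z_-$ to $I$. Thus there is $E\in E_n(R^0_\Gamma)$ such that
\begin{equation}\label{Wsmall}
\|(U-A')E_\pm(U-\kappa)^{-1}-I\|_{\fB_\pm}\leq\theta.
\end{equation}

Choose a monic polynomial $q$ with roots in $\Gamma$ such that $Q=Eq(U)$ has entries in $R$. Then $Q$ is a polynomial in $U$ of the same degree as $q$. Its leading and constant coefficients are the invertible matrices $E(\infty)$ and $q(0)E(0)$, and $Q$ is invertible over $R_\Gamma$. Put
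\[
P=(U-A')Q,\qquad p(z)=(z-\kappa)q(z).
\]
The two series in \eqref{Wsmall} are the expansions of $P\,p(U)^{-1}-I$. Their coefficients are those of $P(x,z)/p(z)-I$ at $z=0$ and at $z=\infty$, because $p$ has constant coefficients and stands on the right. So \eqref{Wsmall} implies \eqref{symbol}.

By Lemma \ref{split}, one basis of $\cM(P)$ gives the cocycle $A\oplus D$. By Lemma \ref{companion}, another basis gives a cocycle within $\eta$ of a constant $C$ with $\|C^{\pm1}\|\leq e^\epsilon$. These two cocycles are conjugate.
\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem \ref{thm2}}}]
Assume (1), and take $\delta_1$ from Lemma \ref{resonance}. Choose $\epsilon>0$ with $e^\epsilon-1<\min\{\delta,\delta_1/2\}$. Apply Proposition \ref{stable} with $\mu=e^{\epsilon/2}$ and $\eta=\delta_1/2$. The matrix $C$ is within $e^\epsilon-1$ of its unitary part. So Lemma \ref{resonance} gives (2), together with the assertion about $D$.

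Assume (2). Lemma \ref{necessary} gives $\gamma_h(A)\leq\gamma_h(A\oplus D)\leq-\log(1-\delta)$ for all $\delta\in(0,1)$, so $\gamma_h(A)=0$. The maps $B(\cdot+\alpha)$ and $B$ are homotopic and $K^1(\T^d)$ is abelian. Therefore $[A]=[(A\oplus D)^B]=0$.
\end{proof}

\begin{remark}
By Proposition \ref{stable}, every cocycle with $[A]=0$ is stably conjugate to cocycles close to bounded constants, whatever its Lyapunov exponents. After stabilization, subcriticality is thus detected by closeness to unitary constants, and not by closeness to arbitrary ones.
\end{remark}

For Theorem \ref{thm3} we need a short path from $I$ to a large operator. We obtain it from Whitehead's lemma and the infinite repetition trick used in Kuiper's theorem \cite{Ku}.

\begin{lemma}\label{path}
Let $g\in\cG_h(\cH)$, $\rho=\max\{\|g\|_h,\|g^{-1}\|_h\}$ and $\ell=24(1+2\log\rho)$. For every $N\geq1$ there are $g_0=I,g_1,\dots,g_N=g^{\oplus\infty}$ in $\cG_h(\cH^{\oplus\infty})$ with $\|g_{j+1}g_j^{-1}-I\|_h\leq e^{\ell/N}-1$.
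\end{lemma}
\begin{proof}
Divide the summands into two infinite families. Then $g^{\oplus\infty}=(f\oplus I)(I\oplus f)$, where $f$ is again a copy of $g^{\oplus\infty}$. After regrouping the summands on which it is the identity, each of the two factors takes the form
\[
f\oplus I\oplus I\oplus\cdots=(f\oplus f^{-1}\oplus f\oplus f^{-1}\oplus\cdots)(I\oplus f\oplus f^{-1}\oplus f\oplus\cdots).
\]
So $g^{\oplus\infty}$ is a product of four operators, each of the form $b\oplus b^{-1}\oplus I$ for some constant orthogonal splitting, with $\|b^{\pm1}\|_h\leq\rho$. Next,
\[
\begin{pmatrix}b&0\\0&b^{-1}\end{pmatrix}=
\begin{pmatrix}I&b\\0&I\end{pmatrix}\begin{pmatrix}I&0\\-b^{-1}&I\end{pmatrix}\begin{pmatrix}I&b\\0&I\end{pmatrix}
\begin{pmatrix}I&-I\\0&I\end{pmatrix}\begin{pmatrix}I&0\\I&I\end{pmatrix}\begin{pmatrix}I&-I\\0&I\end{pmatrix},
\]
and
\[
\begin{pmatrix}I&b\\0&I\end{pmatrix}=\exp\begin{pmatrix}\log\rho&0\\0&0\end{pmatrix}\exp\begin{pmatrix}0&b/\rho\\0&0\end{pmatrix}\exp\begin{pmatrix}-\log\rho&0\\0&0\end{pmatrix}.
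\]
The other triangular factors are treated in the same way. Hence $g^{\oplus\infty}$ is a product of exponentials $e^{a_i}$ with $\sum_i\|a_i\|_h\leq\ell$. Using $e^a=e^{ta}e^{(1-t)a}$, cut this product into $N$ consecutive pieces, in each of which the norms of the exponents add up to at most $\ell/N$. Let $g_j$ be the product of the $j$ rightmost pieces.
\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem \ref{thm3}}}]
Put $\widetilde A=A^{\oplus\infty}$. As $\gamma_h(\widetilde A)=\gamma_h(A)$, one implication follows from Lemma \ref{necessary}.

Conversely, suppose $\gamma_h(A)=0$. Fix $\delta>0$ and take $\delta_1$ from Lemma \ref{resonance}. Apply Lemma \ref{path} to $g=A_N$. Then $\ell=o(N)$, so for large $N$ we have $\|g_{j+1}g_j^{-1}-I\|_h<\delta_1$ for all $j$. Put
\[
B_j(x)=g_j(x-j\alpha)\widetilde A_j(x-j\alpha)^{-1}\qquad(0\leq j\leq N).
\]
Then $B_0=B_N=I$, and
\begin{equation}\label{blocks}
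B_{j+1}(x+\alpha)\widetilde A(x)B_j(x)^{-1}=(g_{j+1}g_j^{-1})(x-j\alpha).
\end{equation}
Let $\sigma$ be the cyclic shift of $\C^N$, which sends the basis vector of index $j$ to that of index $j+1$ modulo $N$. By \eqref{blocks}, $\diag(B_0,\dots,B_{N-1})$ conjugates $\widetilde A\otimes\sigma$ to a cocycle at distance less than $\delta_1$ from the unitary $I\otimes\sigma$. This remains true, with the same conjugacy, for $\widetilde A\otimes\sigma'$ whenever $\sigma'$ is close enough to $\sigma$.

Since $\alpha\notin\mathbb Q^d$, we can choose such a $\sigma'$ with the same eigenvectors as $\sigma$ and with eigenvalues $e^{2\pi ik_j\cdot\alpha}$, $k_j\in\Z^d$. In that eigenbasis, $I\otimes\diag(e_{k_0},\dots,e_{k_{N-1}})$ conjugates $\widetilde A\otimes I_N$ exactly to $\widetilde A\otimes\sigma'$. Finally, $\widetilde A\otimes I_N$ is $\widetilde A$ with its summands renumbered. So a conjugate of $\widetilde A$ is within $\delta_1$ of a constant unitary, and Lemma \ref{resonance} completes the proof.
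\end{proof}

\begin{remark}\label{cohn}
Theorem \ref{thm3} fails for $d=2$ and $\alpha=0$, even if arbitrary constant limits are allowed. Put $s_j=\sin2\pi x_j$ and consider Cohn's matrix \cite{Co}
\[
A=I+X,\qquad X=\begin{pmatrix}s_1s_2&-s_1^2\\s_2^2&-s_1s_2\end{pmatrix}.
\]
As $X^2=0$, we have $A_n=I+nX$, so the cocycle is subcritical. The matrix $X$ vanishes to second order at the origin. Hence, for any conjugate of $A$ or of $A^{\oplus\infty}$, the Taylor coefficient of $x_1x_2$ at the origin has the eigenvalue $4\pi^2$. By Cauchy's estimate, the distance on $\T^2_h$ from such a conjugate to any constant is at least $4\pi^2h^2$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ar} R. Arens, \emph{To what extent does the space of maximal ideals determine the algebra?}, in: Function Algebras (Tulane, 1965), Scott--Foresman, 1966, 164--168.
\bibitem{Av1} A. Avila, \emph{Almost reducibility and absolute continuity I}, arXiv:1006.0704.
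\bibitem{Av2} A. Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. 215 (2015), 1--54.
\bibitem{Av3} A. Avila, \emph{KAM, Lyapunov exponents, and the spectral dichotomy for typical one-frequency Schr\"odinger operators}, arXiv:2308.11071.
\bibitem{AJ} A. Avila and S. Jitomirskaya, \emph{Almost localization and almost reducibility}, J. Eur. Math. Soc. 12 (2010), 93--131.
\bibitem{Bo} J. Bourgain, \emph{On the spectrum of lattice Schr\"odinger operators with deterministic potential II}, J. Anal. Math. 88 (2002), 221--254.
\bibitem{Co} P. M. Cohn, \emph{On the structure of the $\GL_2$ of a ring}, Publ. Math. Inst. Hautes \'Etudes Sci. 30 (1966), 5--53.
\bibitem{Da} K. R. Davidson, \emph{Almost commuting Hermitian matrices}, Math. Scand. 56 (1985), 222--240.
\bibitem{De} A. Devinatz, \emph{The factorization of operator valued functions}, Ann. of Math. 73 (1961), 458--495.
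\bibitem{Do} S. K. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. 8 (1992), 89--122.
\bibitem{ELP} S. Eilers, T. A. Loring and G. K. Pedersen, \emph{Morphisms of extensions of $C^*$-algebras: pushing forward the Busby invariant}, Adv. Math. 147 (1999), 74--109.
\bibitem{El} L. H. Eliasson, \emph{Floquet solutions for the $1$-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992), 447--482.
\bibitem{EL} R. Exel and T. A. Loring, \emph{Invariants of almost commuting unitaries}, J. Funct. Anal. 95 (1991), 364--376.
\bibitem{Fuh} P. A. Fuhrmann, \emph{Algebraic system theory: an analyst's point of view}, J. Franklin Inst. 301 (1976), 521--540.
\bibitem{Fu} A. Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997), 797--815.
\bibitem{Ge} L. Ge, \emph{On the almost reducibility conjecture}, Geom. Funct. Anal. 34 (2024), 32--59.
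\bibitem{GLi} G. Gong and H. Lin, \emph{Almost multiplicative morphisms and almost commuting matrices}, J. Operator Theory 40 (1998), 217--275.
\bibitem{HY} X. Hou and J. You, \emph{Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems}, Invent. Math. 190 (2012), 209--260.
\bibitem{IM} \emph{Invariant metrics and almost reducibility of analytic matrix cocycles}, preprint, arXiv:2612.42696.
\bibitem{Ku} N. H. Kuiper, \emph{The homotopy type of the unitary group of Hilbert space}, Topology 3 (1965), 19--30.
\bibitem{RR} M. Rosenblum and J. Rovnyak, \emph{Hardy Classes and Operator Theory}, Oxford University Press, 1985.
\bibitem{Ro} G.-C. Rota, \emph{On models for linear operators}, Comm. Pure Appl. Math. 13 (1960), 469--472.
\bibitem{Ta} J. L. Taylor, \emph{Topological invariants of the maximal ideal space of a Banach algebra}, Adv. Math. 19 (1976), 149--206.
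\bibitem{Vo1} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. 21 (1976), 97--113.
\bibitem{Vo2} D. Voiculescu, \emph{Asymptotically commuting finite rank unitary operators without commuting approximants}, Acta Sci. Math. (Szeged) 45 (1983), 429--431.
\end{thebibliography}
\end{document}
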